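\documentclass{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\Fl}{\mathscr{F}\!l}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fib}{\mathrm{Fib}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\la}{\mathrm{la}}
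\newcommand{\bc}{\mathrm{bc}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\hot}{\mathbin{\hat\otimes}}

\begin{document}
\title{Classicality and locality for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Classicality, completed cohomology, local Shimura varieties, $p$-adic local Langlands correspondence}

\begin{abstract}
Let $F$ be a totally real field. Jiang proved that a Hecke eigenspace in the completed cohomology of Hilbert modular varieties comes from a classical form when its Galois representation $\rho$ is irreducible and de Rham of regular weights. We strengthen this conclusion when $\rho$ is non-CM and supercuspidal above $p$, by computing the whole locally analytic eigenspace. It has a filtration with $2^{[F:\QQ]}$ steps, each given by classical forms on a quaternionic Shimura variety. Up to multiplicity, it is the quotient of the coherent cohomology of a local Shimura variety by the Hodge filtration of $\rho$. In particular it depends only on the restrictions of $\rho$ to the decomposition groups above $p$. No condition is imposed on $p$, on its ramification in $F$, or on the residual representation.
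\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classicality and locality}
Let $F$ be a totally real field of degree $d\ge2$, let $p$ be a prime, and put $F_p=F\otimes\QQ_p$ and $G=\GL_2(F_p)$. Write $\tilde H^d(K^p,L)$ for the middle degree completed cohomology of the Hilbert modular varieties of tame level $K^p$, with coefficients in a large finite extension $L$ of $\QQ_p$. A continuous representation $\rho:\Gal_{F,S}\to\GL_2(L)$ determines a character $\chi$ of the spherical Hecke algebra $\TT^S$.

The following theorem was proved by Jiang, first in parallel weight \cite[Theorem 1.1.1]{J1} and then in general \cite[Theorem 1.1]{J2}. It extends work of Emerton \cite{Em} and Pan \cite{Pan} over $\QQ$.

\begin{thm}[Jiang]\label{thmJiang}
If $\tilde H^d(K^p,L)[\chi]\neq0$, and $\rho$ is absolutely irreducible and de Rham of regular weights, then $\rho$ is attached to a Hilbert modular eigenform.
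\end{thm}

Classical forms account for only a small part of this eigenspace. When $\rho$ is strongly irreducible, Jiang and Pan \cite{JP} show that
\[
\tilde H^d(K^p,L)^{\la}[\chi]\cong(\otimes\text{-}\mathrm{Ind}_F^{\QQ}\rho)\otimes\Pi^{\la}(\rho)
\]
for a locally analytic representation $\Pi^{\la}(\rho)$ of $G$. The $p$-adic Langlands program predicts that, up to multiplicity, $\Pi^{\la}(\rho)$ depends only on $\rho_p=(\rho|_{\Gal_{F_v}})_{v|p}$. We call this prediction \emph{locality}. Our aim is to determine all of $\Pi^{\la}(\rho)$, and so to prove locality, in the supercuspidal case.

Let $C=\mathbb C_p$, let $\Sigma$ be the set of embeddings $F\to C$, and let $\Sigma_v$ be the subset of those inducing the place $v$. For $I\subset\Sigma$, let $G_I$ be the inner form of $G$ that is non-split at $v$ exactly when $|I\cap\Sigma_v|$ is odd. Let $\mM_I$ be the basic local Shimura variety of infinite level for $G$ and the minuscule coweight supported on $I$. It is a $G$-equivariant $G_I$-torsor over an open subspace $\Fl_I^{\bc}$ of $\Fl_I=\prod_{\tau\in I}\mathbb P^1$.

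The weights of $\rho$ determine an algebraic representation $\bigotimes_\tau V_\tau$ of $G$. On the $\tau$-th projective line, let $\mL_\tau^+$ be the equivariant line bundle with $H^0=V_\tau$, and $\mL_\tau^-$ the one with $H^1=V_\tau$. Put $V_I=\bigotimes_{\tau\in I}V_\tau$ and $\mL_I^\pm=\boxtimes_{\tau\in I}\mL^\pm_\tau$. Given an irreducible supercuspidal representation $\pi_p$ of $G$, with Jacquet--Langlands transfer $\JL_I$ to $G_I$, we define
\[
\HH_I^\pm=\Bigl(\varinjlim_{K'\subset G_I}H_c^{|I|}(\mM_I/K',\mL_I^\pm)\otimes\JL_I\Bigr)_{G_I}\otimes V_{I^c}.
\]
For example $\HH^\pm_\emptyset=\pi_p\otimes V_\Sigma$. In \S\ref{ssLocalMaps} we define, for each $\tau$, a two-dimensional space $D_\tau$ and a $G$-equivariant map
\[
\partial_\tau:D_\tau\otimes\HH^+_{\Sigma\setminus\tau}\to\HH_\Sigma^+ .
\]
All of these objects depend only on $F_p$, $\pi_p$ and the weights.

\begin{thm}\label{thmMain}
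Let $\rho:\Gal_{F,S}\to\GL_2(L)$ be continuous. We assume that

(1) $\tilde H^d(K^p,L)[\chi]\ne0$;

(2) $\rho$ is absolutely irreducible and does not have complex multiplication;

(3) $\rho$ is de Rham of regular weights, not necessarily parallel;

(4) for each $v|p$, the Weil--Deligne representation of $\rho|_{\Gal_{F_v}}$ is absolutely irreducible.

Let $\pi=\pi_\infty\otimes\pi_p\otimes\pi^p$ be the automorphic representation given by Theorem \ref{thmJiang}, and put $\mm=(\pi^p)^{K^p}$. Then:

(a) $\Pi^{\la}(\rho)\hot C$ has a $G$-stable filtration indexed by the subsets $I\subset\Sigma$, with graded pieces $\mm\otimes\HH_I^-$. The first step, $I=\emptyset$, is the space of classical Hilbert modular eigenclasses.

(b) There are lines $\ell_\tau\subset D_\tau$ such that
\[
\Pi^{\la}(\rho)\hot C\;\cong\;\mm\otimes\Bigl(\HH_\Sigma^+\Big/\sum_{\tau\in\Sigma}\partial_\tau(\ell_\tau\otimes\HH^+_{\Sigma\setminus\tau})\Bigr).
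\]

(c) For $\tau\in\Sigma_v$, the space $D_\tau$ carries an action of the Weil group of $F_v$, defined locally, for which it is irreducible. There is an equivariant isomorphism from $D_\tau$ to the $\tau$-component of the de Rham module of $\rho^\flat|_{\Gal_{F_v}}$, unique up to a scalar, and it carries $\ell_\tau$ to the Hodge filtration. Here $\rho^\flat$ is the normalization of $\rho$ recalled in \S\ref{ssCurve}.
\end{thm}

\begin{cor}[Locality]\label{corLocal}
Let $(F,\rho,K^p)$ and $(F',\rho',K'^p)$ both satisfy (1)--(4). Suppose that there is an isomorphism $F_p\cong F'_p$ under which $\rho_p\cong\rho'_p$. Then $\Pi^{\la}(\rho)\hot C$ and $\Pi^{\la}(\rho')\hot C$ are finite direct sums of copies of one and the same representation of $\GL_2(F_p)$.
\end{cor}

\begin{rmk}
For $\GL_2(\QQ_p)$, a formula of the shape (b) was conjectured by Breuil and Strauch and proved by Dospinescu and Le Bras \cite{DLB}. Pan \cite[\S7.3]{Pan} obtained it from the Fontaine operator of the modular curve, and our argument is modelled on his. Qiu and Su \cite{QS} describe, for general $F_v$, the vectors that are analytic for a single embedding. Li, Su and Wu \cite{LSW} treat the quaternion algebra over $\QQ_p$. For $F_v\neq\QQ_p$ we know of no earlier locality theorem for the full space of locally $\QQ_p$-analytic vectors.

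A filtration as in (a) is anticipated in \cite[Remark 1.2.6]{J1}, in connection with a conjecture of Ding \cite{Di}. The contribution of the basic loci to it is computed in \cite[\S1.2]{J1}. The new points here are the vanishing of all the other contributions, the concentration in one degree, and the determination of the extensions.
\end{rmk}

\begin{rmk}
One would like locality for every $\rho$, and for the Banach eigenspace. We do not prove this. Hypothesis (4) is essential to the method, since without it the non-basic Newton strata contribute. The CM case is excluded because we use \cite{JP}. We also make no claim that the $\HH_I^-$ are irreducible.
\end{rmk}

\subsection{Strategy}
We use the geometric results of \cite{J0,J1,J2} and \cite{JP} as inputs. They are stated in Theorems \ref{thmGeom} and \ref{thmCoh}.

\subsubsection{Cleanness}
Jiang filters the Koszul complex of the partial Fontaine operators $\bar d_\tau d_\tau$ by partial de Rham complexes. Their cohomology is that of certain sheaves on $\Fl_I$, which he computes over the basic locus. We prove that their $\chi$-parts vanish outside this locus. The proof is an induction that tests a sheaf along a projective line through a rational point. Two cases remain, and in both a perfectoid disc shows that the obstruction is a Jacquet module of a supercuspidal representation.

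\subsubsection{Two filtrations}
Cleanness bounds cohomological degrees from above, and a translation functor bounds them from below. The two factorizations $d_\tau\bar d_\tau$ and $\bar d_\tau d_\tau$ of the Fontaine operator then give (a) and (b) respectively.

\subsubsection{Reduction to curves}
Each relation in (b) is induced by the Hodge filtration on the de Rham cohomology of one Shimura curve. Since the Weil--Deligne representation is irreducible, Hyodo--Kato theory locates this filtration inside the local space $D_\tau$.

\subsection{Organization of the paper}
Section \ref{secSetup} sets up the sheaves. Section \ref{secClean} proves cleanness. Section \ref{secFontaine} studies the Fontaine complex and proves (a). Section \ref{secHodge} treats Shimura curves, and Section \ref{secLocality} completes the proofs.

\subsection{Notation}
We fix $\bar\QQ_p\cong\mathbb C$ and so identify $\Sigma$ with the set of real places. Spaces and vector spaces are over $C$ unless stated otherwise. Vector spaces and tensor products are solid, and Tate twists are suppressed.

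As in \cite{J1}, the $\tau$-Hodge--Tate weights of $\rho$ are $\frac{k_\tau-w}2$ and $\frac{2-k_\tau-w}2$ with $k_\tau\le0$. So $\pi$ has weight $(2-k,w)$. We omit $w$ from the notation. For $J\subset\Sigma$, the tuple $s_Jk$ is obtained from $k$ by replacing $k_\tau$ with $2-k_\tau$ for $\tau\in J$. The letters $a,b$ denote tuples of this form.

From now on $\rho$ satisfies (1)--(4). It is strongly irreducible by \cite[Lemma 5.2.9]{J1}. By local-global compatibility at $p$ \cite{Sk}, the representation $\pi_p$ is supercuspidal and is determined by $\rho_p$.

\section{Partial de Rham complexes}\label{secSetup}

\subsection{Sheaves on de Rham stacks}
A \emph{sheaf} on $Y$ will mean an object of the derived category of quasicoherent sheaves on the analytic de Rham stack of $Y$ over $C$ \cite{RC,ABLRS,J0}. We use the following properties, as in \cite[\S3.4]{J1}.
\begin{itemize}
\item There is a six functor formalism, with base change, the projection formula and excision.
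\item On a smooth partially proper rigid space, the constant sheaf computes de Rham cohomology, with or without supports. A vector bundle defines a sheaf that computes its coherent cohomology, and differential operators define morphisms of such sheaves.
\item On a profinite set, the functor of global sections is conservative.
\item A torsor $\tilde Y\to Y$ under a $p$-adic Lie group $\Gamma$ induces a torsor under the smooth incarnation of $\Gamma$. Hence a complex $W$ of smooth $\Gamma$-representations defines a sheaf $\Loc(W)$ on $Y$.
\end{itemize}
If $W=\text{c-Ind}_{K'}^\Gamma1$, then $\Loc(W)$ is the extension with proper supports of the constant sheaf along $\tilde Y/K'\to Y$. These representations generate under colimits. So for any sheaf $\mathcal E$ on $Y$,
\begin{equation}\label{eqTorsor}
R\Gamma_c(Y,\Loc(W)\otimes\mathcal E)\cong\bigl(R\Gamma_c(\tilde Y,\mathcal E)\otimes W\bigr)_{h\Gamma},
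\end{equation}
where $h\Gamma$ denotes derived smooth coinvariants and $R\Gamma_c(\tilde Y,\mathcal E)=\varinjlim_{K'}R\Gamma_c(\tilde Y/K',\mathcal E)$.

\begin{lem}\label{lemDisc}
Let $K/\QQ_p$ be finite. Let $\mathbf B$ be the Banach--Colmez space of sections of $\mO(1)$ or of $\mO(1/2)$ on the Fargues--Fontaine curve of $K$. Then $R\Gamma_c(\mathbf B,C)\cong C[-2]$.
\end{lem}
\begin{proof}
The space $\mathbf B$ is the universal cover of a one-dimensional formal $\mO_K$-module of height one or two \cite[\S II.2]{FS}. So it is the limit of a tower of open discs with finite \'etale transition maps. Each disc has $R\Gamma_c=C[-2]$. The pullback maps are injective because of the trace.
\end{proof}

\subsection{Quaternionic Shimura varieties}
For $T\subset\Sigma$, let $\mS_T$ be the quaternionic Shimura variety of \cite[\S2.2]{J1}, of tame level $K^p$ and infinite level at $p$. It has dimension $d-|T|$ and its group at $p$ is $G_T$. For $T=\emptyset$ it is the Hilbert modular variety, and we take its toroidal compactification.

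For $I\subset T^c$ there is a Hodge--Tate period map $\pi_{T,I}:\mS_T\to\Fl_{T,I}\cong(\mathbb P^1)^I$. We recall its description from \cite[\S2.8]{J1}. At each $v|p$, start from the semistable rank two bundle of degree $|T\cap\Sigma_v|$ on the Fargues--Fontaine curve of $F_v$. A point of $\Fl_{T,I}$ enlarges it by length one at each of the points $x_\tau$, $\tau\in I\cap\Sigma_v$. The point is \emph{basic} if the resulting bundles are all semistable.

Over the basic locus $\Fl_{T,I}^{\bc}$, trivializing these bundles gives a $G_{T\cup I}$-torsor $\mM_{T,I}$. We have $\Fl_{\emptyset,I}=\Fl_I$ and $\mM_{\emptyset,I}=\mM_I$. We need three facts.

\begin{itemize}
\item The quotient $\mM_{T,I}/G_T$ is the basic locus for the inverse modification. It is smooth and connected, by \cite[Lemma 2.8.5]{J1} applied to the dual bundles.
\item For $I_0\subset I$, call a point of $\Fl_{T,I}$ \emph{$I_0$-basic} if its image in $\Fl_{T,I_0}$ is basic. Composing modifications gives a $G_{T\cup I_0}$-torsor over the $I_0$-basic locus,
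\begin{equation}\label{eqCompose}
\Fl_{T\cup I_0,I\setminus I_0}\times\mM_{T,I_0}\to\Fl_{T,I}.
\end{equation}
The preimage of the basic locus is $\Fl^{\bc}_{T\cup I_0,I\setminus I_0}\times\mM_{T,I_0}$.
\item Let $I\neq\emptyset$, and let $Z_{T,I}$ be the set of points that are $I_0$-basic for no non-empty $I_0\subset I$. It is empty if $|T\cap\Sigma_v|$ is odd for some $v$ with $I\cap\Sigma_v\ne\emptyset$. Otherwise it is the diagonally embedded product of the sets $\mathbb P^1(F_v)$ over these $v$, which is the $G_T$-orbit of $\infty_I=(\infty,\dots,\infty)$. See \cite[Lemma 2.8.5 and \S3.4]{J1}.
\end{itemize}

Let $\omega^a_T$ be the automorphic bundle of weight $a$ on $\mS_T$, with smooth sections. Suppose $I'\subset T^c$ and $a_\tau=k_\tau$ for $\tau\in I'$. Then $\dR_{I'}(\omega_T^a)$ denotes the Koszul complex of the theta operators in the directions $I'$.

On $\mS_\emptyset$ there are sheaves $\nabla^{a,b}$, of weight $a$ along the Shimura variety and weight $b$ along the flag variety \cite[\S\S3.1--3.2]{J1}. The sheaf $\nabla^{a,a}$ is the eigenspace $\mO^{\la,a}$ of the horizontal action on $\mO^{\la}$. The operator $d_\tau$ changes $a_\tau$ from $k_\tau$ to $2-k_\tau$, and $\bar d_\tau$ does the same to $b_\tau$. These operators commute up to sign. We write $\dR_{I,J}(\nabla^{a,b})$ for the Koszul complex of the $d_\tau$ with $\tau\in I$ and the $\bar d_\tau$ with $\tau\in J$. Let $\mL^b$ be the equivariant line bundle of degree $(-b_\tau)_\tau$ on $\Fl_\Sigma$. Its $\tau$-th factor is $\mL^+_\tau$ if $b_\tau=k_\tau$ and $\mL_\tau^-$ if $b_\tau=2-k_\tau$.

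\begin{thm}[Jiang]\label{thmGeom}
The functors $(\pi_{T,I})_*$ commute with colimits and base change, and satisfy the projection formula. The following isomorphisms are equivariant for the groups at $p$ and for the Hecke operators away from $p$.

(1) We have $\nabla^{a,b}\cong\omega_\emptyset^a\otimes\pi_{\emptyset,\Sigma}^*\mL^b$. The operator $d_\tau$ acts through the first factor. The operator $\bar d_\tau$ is induced by the dual BGG operator $\mL_\tau^+\to\mL_\tau^-$, whose fibre is the constant sheaf $V_\tau$.

(2) Let $I_0\subset I\subset I'\subset T^c$. The pullback of $(\pi_{T,I})_*\dR_{I'}(\omega^a_T)$ along \eqref{eqCompose} is isomorphic to the pullback of
\[
(\pi_{T\cup I_0,I\setminus I_0})_*\dR_{I'\setminus I_0}(\omega^a_{T\cup I_0})
\]
from the first factor. This respects the stupid filtrations in the directions $I'\setminus I_0$.
\end{thm}
\begin{proof}[References]
The first assertion and (1) are \cite[Lemmas 3.4.1 and 3.2.8]{J1}. Part (2) is the first isomorphism of \cite[Lemma 3.3.14]{J1}, pulled back by \cite[Theorem 3.3.9 and Lemma 3.2.12]{J1} and pushed forward as in step (3) of the proof of \cite[Proposition 3.4.4]{J1}. That isomorphism comes from the projection of the standard flag variety that forgets the factors in $I_0$. So it respects the filtrations in the other directions.
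\end{proof}

\subsection{The $\chi$-part}
The completed Hecke algebra $\hat\TT^S$ is Noetherian. Choose finitely many elements of $\TT^S\otimes L$ that generate the kernel of $\chi$ on $\hat\TT^S\otimes L$. For a complex or sheaf $A$ with a Hecke action, let $A_\chi$ be its local cohomology along these elements. This functor is exact on derived categories and commutes with the operations above.

Every eigensystem in the coherent cohomology of $\omega^a_T$ occurs in the Betti cohomology of the Hilbert modular variety with algebraic coefficients. So it factors through $\hat\TT^S$, and $(-)_\chi$ removes it unless it equals $\chi$. The automorphic description of coherent cohomology, the Jacquet--Langlands correspondence and strong multiplicity one now give
\begin{equation}\label{eqClassical}
R\Gamma(\mS_T,\omega_T^a)_\chi\cong\mm\otimes\JL_T[-n],\qquad n=\#\{\tau\notin T:a_\tau=k_\tau\}.
\end{equation}
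For $I\subset I'\subset T^c$ we put
\[
\mF_T^I(I',a)=\bigl((\pi_{T,I})_*\dR_{I'}(\omega^a_T)\bigr)_\chi .
\]
For $I_1\subset I$, its direct image on $\Fl_{T,I_1}$ is $\mF_T^{I_1}(I',a)$. By \eqref{eqClassical} and the stupid filtration, the cohomology groups of $\mF_T^\emptyset(I',a)$ are finite successive extensions of copies of $\JL_T$. We call a bounded complex of smooth $G_T$-representations with this property \emph{cuspidal}.

\section{Cleanness}\label{secClean}

\subsection{Two local calculations}
Fix $v|p$, put $K=F_v$, and assume that $|T\cap\Sigma_v|$ is even. After twisting by a line bundle, the initial bundle at $v$ is $\mO e_1\oplus\mO e_2$. Let $\infty$ be the line spanned by $e_1$, and let $N\cong K$ be the unipotent radical of its stabilizer in $\GL_2(K)$. At the other places the modifications below are trivial, so we leave those places out of the notation. The arguments are de Rham versions of calculations familiar from \cite{FS,ALB}.

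\begin{lem}\label{lemOne}
Let $\sigma\in\Sigma_v\setminus T$, and let $W$ be a cuspidal complex for $G_{T\cup\sigma}$. Then $R\Gamma_c(\Fl_{T,\sigma}^{\bc},\Loc(W))_N=0$.
\end{lem}
\begin{proof}
The space $\mM=\mM_{T,\sigma}$ parametrizes pairs $(s_1,s_2)$ of sections of $\mO(1/2)$ with $s_1\wedge s_2\in K^\times t_\sigma$. Here $t_\sigma$ is a section of $\mO(1)$ with divisor $x_\sigma$. By stability, a nowhere zero family $s_1$ of sections gives an exact sequence $0\to\mO\to\mO(1/2)\to\mO(1)\to0$. So the lifts $s_2$ of a given section of $\mO(1)$ form a torsor under $K$, and
\[
\mM/N\cong(\mathbf B\setminus0)\times K^\times ,
\]
where $\mathbf B$ is the space of sections of $\mO(1/2)$.

Let $D^\times=\mathrm{Aut}(\mO(1/2))$. By Lemma \ref{lemDisc} and excision, $R\Gamma_c(\mathbf B\setminus0,C)$ has one-dimensional cohomology in degrees $1$ and $2$, and no other cohomology. The norm one group $D^1$ is the commutator subgroup of $D^\times$. So it acts trivially on the cohomology of $\mM/N$.

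By \eqref{eqTorsor}, the complex in the statement is $(R\Gamma_c(\mM/N,C)\otimes W)_{hD^\times}$. The transfer of a supercuspidal representation has no $D^1$-invariants. Since $D^1$ is compact and normal, the complex vanishes.
\end{proof}

\begin{lem}\label{lemTwo}
Let $I=\{\sigma,\tau\}\subset\Sigma_v\setminus T$. Let $\mathbb A^1\subset\Fl_{T,I}$ be the locus $z_\tau=\infty$, $z_\sigma\neq\infty$. It is contained in the basic locus, and $R\Gamma_c(\mathbb A^1,\Loc(W))=0$ for every cuspidal complex $W$ for $G_{T\cup I}$.
\end{lem}
\begin{proof}
The bundle at $z\in\mathbb A^1$ is obtained from $\mO(x_\tau)e_1\oplus\mO e_2$ by allowing a simple pole at $x_\sigma$ along $e_2+ze_1$. It is therefore an extension of $\mO(x_\sigma)$ by $\mO(x_\tau)$. Both have degree one, so it is semistable.

The splittings of this extension form a reduction of the $\GL_2(K)$-torsor $\mM_{T,I}|_{\mathbb A^1}$ to a unipotent subgroup $N'\cong K$. A splitting is a section $e_2+fe_1$ with $f\in H^0(\mO(x_\tau))$ and $f(x_\sigma)=z$. So the total space of the $N'$-torsor is the space $\mathbf B$ of sections of $\mO(1)$, with $N'$ acting by translations.

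The action of $N'$ on the line $H^2_c(\mathbf B,C)$ extends to $K\rtimes K^\times$, so it is trivial. By \eqref{eqTorsor} and Lemma \ref{lemDisc},
\[
R\Gamma_c(\mathbb A^1,\Loc(W))\cong W_{N'}[-2].
\]
This vanishes because $W$ is supercuspidal at $v$.
\end{proof}

\subsection{Vanishing outside the basic locus}
Let $j$ denote the inclusion of the basic locus.

\begin{prop}\label{propClean}
For all $T$, all $I\subset I'\subset T^c$ and all $a$ as above,
\[
\mF_T^I(I',a)\cong j_!\Loc\bigl(\mF^\emptyset_{T\cup I}(I'\setminus I,a)\bigr).
\]
\end{prop}
\begin{proof}
Write $\mF=\mF_T^I(I',a)$. Over the basic locus the isomorphism is Theorem \ref{thmGeom}(2) with $I_0=I$. We show that $\mF$ vanishes on the complement. We use induction on $|I|$, for all $T$, $I'$ and $a$ at once. The case $I=\emptyset$ is trivial.

Let $I_0\subset I$ be non-empty. By Theorem \ref{thmGeom}(2) and induction, $\mF$ vanishes on the non-basic part of the $I_0$-basic locus. So $\mF$ is supported on $\Fl^{\bc}_{T,I}\sqcup Z_{T,I}$. We may assume that $Z_{T,I}\neq\emptyset$. By equivariance it remains to show that the fibre $\mF_\infty$ at $\infty_I$ is zero.

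\emph{Case 1: $I=\{\sigma\}$.} Excision gives a triangle of smooth representations
\[
R\Gamma_c(\Fl_{T,\sigma}^{\bc},\mF)\to\mF_T^\emptyset(I',a)\to\mathrm{Ind}_B^{\GL_2(K)}\mF_\infty ,
\]
where $B$ is the stabilizer of $\infty$. Apply the exact functor of $N$-coinvariants. The first term is killed by Lemma \ref{lemOne}, and the second is killed because it is cuspidal. For any smooth $B$-representation $M$, the open Bruhat cell contributes a copy of $M$ to $(\mathrm{Ind}_B^{\GL_2(K)}M)_N$. Hence all cohomology groups of $\mF_\infty$ vanish.

Now suppose that $|I|\ge2$. Choose $\sigma\in I$, and let $\Lambda\cong\mathbb P^1$ be the fibre of $\Fl_{T,I}\to\Fl_{T,I\setminus\sigma}$ over $\infty_{I\setminus\sigma}$. This point is not basic. By base change and induction,
\begin{equation}\label{eqLine}
R\Gamma(\Lambda,\mF)=\mF_T^{I\setminus\sigma}(I',a)|_{\infty_{I\setminus\sigma}}=0 .
\end{equation}

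\emph{Case 2: $I=\{\sigma,\tau\}\subset\Sigma_v$.} By Lemma \ref{lemTwo}, $R\Gamma_c(\Lambda\setminus\infty,\mF)=0$. Together with \eqref{eqLine} this gives $\mF_\infty=0$.

\emph{Case 3: all other $I$.} We claim that no point of $\Lambda$ is basic. At a place $v$, put $n=|I\cap\Sigma_v|$ and suppose that $r$ of the corresponding coordinates equal $\infty$. Then the modified bundle has degree $n$, and $e_1$ spans a line subbundle of degree $r$. So the bundle is unstable if $r>n/2$. If $I$ meets a place other than that of $\sigma$, we have $r=n\geq1$ there. Otherwise $I\subset\Sigma_v$ with $n\ge3$, and $r\ge n-1>n/2$. This proves the claim.

Therefore $\mF|_\Lambda$ is supported on the profinite set $\Lambda\cap Z_{T,I}$. Its global sections vanish by \eqref{eqLine}, so it is zero.
\end{proof}

\begin{rmk}\label{rmkDual}
The proof used only that $\pi$ is cuspidal with $\pi_p$ supercuspidal. In particular it also applies to the contragredient of $\pi$.
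\end{rmk}

For a complex $W$ of smooth $G_I$-representations, put
\[
\Phi_I^\pm(W)=R\Gamma_c(\Fl_I^{\bc},\Loc(W)\otimes\mL_I^\pm)\otimes V_{I^c}.
\]
Each $\mM_I/K'$ is a partially proper rigid space of dimension $|I|$, so its compactly supported coherent cohomology vanishes above degree $|I|$. By \eqref{eqTorsor}, $\Phi_I^\pm(\JL_I)$ lies in degrees $\le|I|$, and its cohomology in degree $|I|$ is $\HH_I^\pm$.

\begin{cor}\label{corPieces}
For $I\subset\Sigma$, define
\[
A_I^+=R\Gamma\bigl(\dR_{I,I^c}(\nabla^{s_{I^c}k,\,k})\bigr)_\chi,\qquad
A_I^-=R\Gamma\bigl(\dR_{I,I^c}(\nabla^{k,\,s_Ik})\bigr)_\chi .
\]
Then there are $G\times\TT^S$-equivariant isomorphisms
\[
A_I^+\cong\mm\otimes\Phi_I^+(\JL_I),\qquad A_I^-\cong\mm\otimes\Phi_I^-(\JL_I)[-(d-|I|)],
\]
where $\TT^S$ acts on $\mm$ through $\chi$. In particular $A_I^+\in D^{\le|I|}$ and $A_I^-\in D^{\le d}$.
\end{cor}
\begin{proof}
By Theorem \ref{thmGeom}(1) and the projection formula,
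\[
A_I^\pm=R\Gamma(\Fl_I,\mF_\emptyset^I(I,a)\otimes\mL_I^\pm)\otimes V_{I^c},
\]
with $a=s_{I^c}k$ for the sign $+$ and $a=k$ for the sign $-$. Now apply Proposition \ref{propClean} and \eqref{eqClassical}.
\end{proof}

\section{Fontaine operator}\label{secFontaine}

\subsection{Completed cohomology}
We use the following results on the Galois side.

\begin{thm}[Jiang, Jiang--Pan]\label{thmCoh}
(1) For each $a$, the complex $R\Gamma(\nabla^{a,a})_\chi$ lies in $D^{\ge d}$. The $\chi$-eigenspace of its cohomology in degree $d$ is isomorphic to $\Pi^{\la}(\rho)\hot C$.

(2) The sheaves $\nabla^{a,a}$ are, after extension of scalars to $C$, the graded pieces of a $\mathbb Z^\Sigma$-filtration on a sheaf $\mathcal E$, with $\nabla^{k,k}$ as the top quotient. The $\chi$-eigenspace in $H^d(\mathcal E)$ is $D_{\mathrm{pdR}}$ of $\tilde H^d(K^p,L)^{\la}[\chi]$. The Fontaine operator of $\mathcal E$ is a sum $\theta=\sum_\tau\theta_\tau$ of filtered operators. Each $\theta_\tau$ vanishes on the graded pieces of the $\tau$-th filtration, and induces a non-zero multiple of $\bar d_\tau d_\tau$ from $\nabla^{k,k}$ to $\nabla^{s_\tau k,s_\tau k}$.
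\end{thm}
\begin{proof}[References]
By \cite{JP}, as stated in \cite[Theorem 5.2.8]{J1}, completed cohomology localized at $\chi$ is concentrated in degree $d$, and the partial Sen operators are given by the horizontal action. The infinitesimal character of the eigenspace is determined in \cite[Proposition 5.2.12]{J1}. Part (1) follows by the primitive comparison and \cite[Proposition 4.2.3]{J1}, as in \cite[\S5.3]{J1}. The summand indexed by $a$ corresponds to one of the $2^d$ common eigenlines of the partial Sen operators on the tensor induction of $\rho$. Part (2) is \cite[Theorem 1.3]{J2} and the discussion preceding it.
\end{proof}

The next lemma uses a translation functor. Compare \cite{Di,Su}.

\begin{lem}\label{lemLower}
If $b_\tau\ge a_\tau$ for all $\tau$, then $R\Gamma(\nabla^{a,b})_\chi\in D^{\ge d}$.
\end{lem}
\begin{proof}
The case $b=a$ is Theorem \ref{thmCoh}(1). It suffices to pass from a tuple $b$ with $b_\tau=k_\tau$ to the tuple $b'$ obtained by replacing $b_\tau$ with $2-k_\tau$.

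Put $n=2-2k_\tau$, and let $E=\mathrm{Sym}^n\otimes\det^{-n/2}$, a representation of the $\tau$-th factor. Then $E\otimes\mL^b$ is filtered by line bundles whose degrees in the direction $\tau$ are $-k_\tau-n,\,-k_\tau-n+2,\dots,-k_\tau+n$, starting with the subbundle. The Casimir operator acts on a line bundle of degree $r$ through $(r+1)^2$. So its generalized eigenspace for $(1-k_\tau)^2$ is a direct summand $\Theta$ of the sheaf $E\otimes\mL^b$ that fits in an exact sequence
\[
0\to\mL^{b'}\to\Theta\to\mL^b\to0 .
\]
By Theorem \ref{thmGeom}(1), $R\Gamma(\nabla^{a,b'})_\chi$ is the fibre of a map from a direct summand of $E\otimes R\Gamma(\nabla^{a,b})_\chi$ to $R\Gamma(\nabla^{a,b})_\chi$. Both terms lie in $D^{\ge d}$, and hence so does the fibre.
\end{proof}

\subsection{The Bernstein--Gelfand--Gelfand--Fontaine complex}
Let $\mathscr K$ be the $\chi$-part of the cohomology complex of the Koszul complex of the operators $\bar d_\tau d_\tau$:
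\[
\mathscr K=R\Gamma\Bigl(\nabla^{k,k}\to\bigoplus_\tau\nabla^{s_\tau k,s_\tau k}\to\cdots\to\nabla^{s_\Sigma k,s_\Sigma k}\Bigr)_\chi .
\]
For composable maps $f,g$ there is a triangle $\Fib(f)\to\Fib(gf)\to\Fib(g)$. We apply it in each direction, as in \cite[\S4.6]{J1}, in two ways.
\begin{itemize}
\item Taking $f=\bar d_\tau$ and $g=d_\tau$ filters $\mathscr K$ by the complexes $A_I^-$, with $A_\emptyset^-$ as the first step.
\item Taking $f=d_\tau$ and $g=\bar d_\tau$ filters $\mathscr K$ by the complexes $A_I^+$. The first step is $A_\Sigma^+$, the next is $\bigoplus_\tau A^+_{\Sigma\setminus\tau}$, and the others have $|I|\le d-2$.
\end{itemize}
Let $\delta_\tau:A^+_{\Sigma\setminus\tau}[-1]\to A_\Sigma^+$ be the connecting map of the second filtration.

\begin{prop}\label{propK}
The complex $\mathscr K$ is concentrated in degree $d$, and $H^d(\mathscr K)\cong\Pi^{\la}(\rho)\hot C$. This representation has a filtration with graded pieces $\mm\otimes\HH_I^-$, and there is an exact sequence
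\begin{equation}\label{eqPres}
\bigoplus_\tau H^{d-1}(A^+_{\Sigma\setminus\tau})\xrightarrow{(\delta_\tau)}H^d(A_\Sigma^+)\to H^d(\mathscr K)\to0 .
\end{equation}
\end{prop}
\begin{proof}
Every term $\nabla^{a,b}$ of the complex defining $A_I^-$ satisfies $b_\tau\ge a_\tau$ for all $\tau$. So $A_I^-\in D^{\ge d}$ by Lemma \ref{lemLower}. By Corollary \ref{corPieces}, $A_I^-\cong\mm\otimes\HH_I^-[-d]$. This gives the concentration and the filtration. The bounds $A_I^+\in D^{\le|I|}$ applied to the second filtration give \eqref{eqPres}.

It remains to identify $H^d(\mathscr K)$. By Theorem \ref{thmCoh}(1), it is the common kernel of the operators $\bar d_\tau d_\tau$ on $H^d(R\Gamma(\nabla^{k,k})_\chi)$. By \eqref{eqPres} and Corollary \ref{corPieces}, $\TT^S$ acts on it through $\chi$. So it is contained in the $\chi$-eigenspace.

Conversely, let $x$ lie in the $\chi$-eigenspace. Since $\nabla^{k,k}$ accounts for an extreme Hodge--Tate weight, $x$ lifts to an element $\tilde x$ of $D_{\mathrm{pdR}}$ of the eigenspace. As $\rho$ is de Rham, so is its tensor induction, and $\theta\tilde x=0$.

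Let $\mathcal E_\tau$ be the quotient of $\mathcal E$ with graded pieces $\nabla^{k,k}$ and $\nabla^{s_\tau k,s_\tau k}$. For $\sigma\ne\tau$, the composite of $\theta_\sigma$ with $\mathcal E\to\mathcal E_\tau$ is zero. Therefore $\bar d_\tau d_\tau x$ maps to zero in $H^d(R\Gamma(\mathcal E_\tau)_\chi)$. That map is injective on $H^d(R\Gamma(\nabla^{s_\tau k,s_\tau k})_\chi)$, because $R\Gamma(\nabla^{k,k})_\chi\in D^{\geq d}$. So $\bar d_\tau d_\tau x=0$. Thus $H^d(\mathscr K)$ is the whole eigenspace, which is $\Pi^{\la}(\rho)\hot C$.
\end{proof}

Since $A_\emptyset^-$ is the classical coherent cohomology tensored with $V_\Sigma$, this proves Theorem \ref{thmMain}(a). It also shows that $\mm\ne0$.

\section{Hodge filtration}\label{secHodge}

In this section we fix $\tau\in\Sigma_v$, and put $K=F_v$, $I=\Sigma\setminus\tau$ and $\mM^\tau=\mM_{I,\tau}$. At $v$, the space $\mM^\tau$ is the Drinfeld tower if $G_I$ is non-split there, and the Lubin--Tate tower otherwise. We write $H^*(\mM^\tau)$ for the direct limit of the cohomology of the quotients $\mM^\tau/K_p$, for compact open $K_p\subset G_I$.

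\subsection{Shimura curves}\label{ssCurve}
The variety $X=\mS_I$ is a tower of proper Shimura curves, defined over $K$ through $\tau$. The complex $\dR_\tau(\omega^k_I)$ is the dual BGG complex of a flat bundle $\mV$, which corresponds to an $L$-local system $\mathbb V$. By \cite{Ca2},
\[
H^1_{\text{\'et}}(X,\mathbb V)_\chi\cong\mm\otimes\JL_I\otimes\rho^\flat .
\]
Here $L$ is enlarged so that $\mm$ and $\JL_I$ are defined over it. The representation $\rho^\flat$ is $\rho$ up to duality and a twist by powers of $\det\rho$ and of the cyclotomic character. These are fixed by the normalization of the canonical model, and all that matters is that $\rho^\flat|_{\Gal_K}$ is determined by $\rho|_{\Gal_K}$.

Let $D_\tau(\rho)$ be the $\tau$-component of the de Rham module of $\rho^\flat|_{\Gal_K}$, extended to $C$. It carries the Hodge line and the irreducible Weil--Deligne action of $W_K$. The de Rham comparison theorem \cite{DLLZ} gives a filtered isomorphism
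\begin{equation}\label{eqCurve}
\mF_I^\emptyset(\tau,k)=R\Gamma_{\dR}(X,\mV)_\chi\cong\mm\otimes\JL_I\otimes D_\tau(\rho)[-1].
\end{equation}
The Hodge line corresponds to $H^0(X,\omega_I^{s_\tau k})_\chi$.

We use the classical uniformization of the basic locus. It is due to \v Cerednik and Drinfeld in the non-split case (see \cite{BZ}), and to Carayol \cite{Ca1,Ca2} in the split case. It is an isomorphism
\begin{equation}\label{eqUnif}
X^{\bc}\cong(\mS_\Sigma\times\mM^\tau)/G_\Sigma ,
\end{equation}
where $\mS_\Sigma$ is a profinite set. It is compatible with $G_I$, the Hecke operators away from $p$ and the Hodge--Tate period maps. It is also compatible with the Weil descent datum on $\mM^\tau$, which we normalize accordingly once and for all.

The universal modification on $\mM^\tau$ trivializes the flat bundle $\mV$. So \eqref{eqUnif} identifies the restriction of $\mF_I^\tau(\tau,k)$ to the basic locus with $\mm\otimes\Loc(\JL_\Sigma)$. Define the local complex
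\[
\Psi_\tau=R\Gamma_c(\Fl^{\bc}_{I,\tau},\Loc(\JL_\Sigma)).
\]
By Proposition \ref{propClean}, extension by zero is an isomorphism
\begin{equation}\label{eqPsi}
\mm\otimes\Psi_\tau\cong R\Gamma_{\dR}(X,\mV)_\chi .
\end{equation}
Hence $\Psi_\tau\cong D_\tau\otimes\JL_I[-1]$, where
\[
D_\tau:=\Hom_{G_I}(\JL_I,H^1(\Psi_\tau))
\]
is two-dimensional. The full Hecke algebra away from $p$ acts irreducibly on $\mm$. So \eqref{eqCurve} and \eqref{eqPsi} give an isomorphism $\iota_\rho:D_\tau\to D_\tau(\rho)$, well defined up to a scalar. We define $\ell_\tau\subset D_\tau$ to be the preimage of the Hodge line.

\subsection{The Weil group action}
The following argument is modelled on the case of trivial coefficients in \cite{CDN}.

\begin{prop}\label{propHK}
The action of $W_K$ on $D_\tau$ obtained by transport along $\iota_\rho$ depends only on $F_p$, $\pi_p$ and the weights.
\end{prop}
\begin{proof}
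\emph{Step 1: a local embedding of $D_\tau$.} Put
\[
\mathbb D=\Hom_{G_I\times G_\Sigma}\bigl(\JL_I\otimes\JL_\Sigma^\vee,\,H^1_{\dR}(\mM^\tau)\bigr).
\]
Pull back a class in $H^1_{\dR}(X,\mV)_\chi$ along \eqref{eqUnif}. Pairing the result with a compactly supported class on $\mM^\tau$ gives a classical form on $\mS_\Sigma$ with eigensystem $\chi$, that is, an element of $\mm\otimes\JL_\Sigma$. In this way pullback defines a map $r_\rho:D_\tau(\rho)\to\mathbb D$.

The group $H^0_{\dR,c}(\mM^\tau)$ vanishes, and $H^2_{\dR,c}(\mM^\tau)$ is dual to $H^0$, on which the derived group of $G_\Sigma$ at $v$ acts trivially. So by \eqref{eqTorsor} and supercuspidality,
\[
H^1(\Psi_\tau)=(H^1_{\dR,c}(\mM^\tau)\otimes\JL_\Sigma)_{G_\Sigma}.
\]
The composite $r_\rho\iota_\rho:D_\tau\to\mathbb D$ is given by forgetting supports and summing over $G_\Sigma$-translates. Up to a scalar it is therefore a local map, independent of $\rho$.

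The map $r_\rho$ is injective. Indeed, a class with zero pullback is orthogonal to every class on $X$ that is pushed forward from $H^1_{\dR,c}(\mM^\tau)$. By \eqref{eqPsi} for the contragredient of $\pi$ (Remark \ref{rmkDual}), these classes span the Poincar\'e dual of $H^1_{\dR}(X,\mV)_\chi$.

It now suffices to define a local action of $W_K$ on $\mathbb D$ for which $r_\rho$ is equivariant.

\emph{Step 2: the local action.} At finite level, $\mM^\tau$ is exhausted by dagger affinoid curves $Y$. Their Hyodo--Kato cohomology is finite-dimensional over $\breve\QQ_p$, with a smooth action of an open subgroup of inertia, and $H^1_{\HK}(Y)\otimes C\cong H^1_{\dR}(Y)$ \cite{CN}. The Weil descent datum makes $W_K$ act semilinearly on the system of these groups. Composing each element with the appropriate power of Frobenius gives a linear action on $H^1_{\dR}(\mM^\tau)$, which commutes with $G_I\times G_\Sigma$.

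Let $\mathbf D$ be the isocrystal with $L$-coefficients attached to the basic element defining $\mM^\tau$ and to the algebraic representation defining $\mathbb V$. As a representation of $G_\Sigma$, it is that algebraic representation tensored with a module of rank one over $L\otimes\breve\QQ_p$. By the same linearization, $W_K$ acts on the latter through a character $\eta$. We give $\mathbb D$ the action on $H^1_{\dR}(\mM^\tau)$ twisted by $\eta$. This definition is local.

\emph{Step 3: equivariance.} Let $\mathbb B$ be the period sheaf of functions on the Frobenius cover of the Fargues--Fontaine curve. The universal modification gives an isomorphism
\begin{equation}\label{eqB}
\mathbb V\otimes\mathbb B[1/t]\cong\mathbf D\otimes\mathbb B[1/t]
\end{equation}
on the pro-\'etale site of $\mM^\tau/K_p$. It has poles of bounded order, and is compatible with Frobenius and with the Weil descent datum.

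We use Bosco's comparison theorem \cite[\S\S4--5]{Bo}. For smooth rigid or dagger spaces, it identifies $B$-cohomology with $(R\Gamma_{\HK}\otimes B_{\log})^{N=0}$, and $B$-cohomology agrees with the pro-\'etale cohomology of $\mathbb B$ up to a bounded power of $t$. The identification is functorial, and is compatible with Frobenius, with the Galois action and with the de Rham comparison over $B_{\dR}$.

Fix a point of $\mS_\Sigma$. Pulling back along \eqref{eqUnif} and applying \eqref{eqB} gives maps
\[
H^1_{\text{\'et}}(X,\mathbb V)_\chi\to\mathbf D\otimes H^1_{\HK}(Y)\otimes B_{\log}[1/t].
\]
They have Frobenius-invariant image, and as $Y$ varies they form a $W_K$-equivariant system. Extend them $B_{\log}[1/t]$-linearly and restrict to $D_{\mathrm{pst}}(H^1_{\text{\'et}}(X,\mathbb V)_\chi)$.

At each finite level, an open subgroup of inertia acts trivially on this last space and on $\mathbf D\otimes H^1_{\HK}(Y)$. Its invariants in $B_{\log}[1/t]$ are $\breve\QQ_p$. So we obtain maps
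\[
D_{\mathrm{pst}}(H^1_{\text{\'et}}(X,\mathbb V)_\chi)\to\mathbf D\otimes H^1_{\HK}(Y)
\]
that commute with Frobenius and with $W_K$, and hence with the linearized actions.

The trivialization of $\mV$ on $\mM^\tau$ is the one induced by \eqref{eqB} over $B_{\dR}$. So the $\tau$-components of these maps, extended to $C$, are the pullback maps in de Rham cohomology. This holds at every point of $\mS_\Sigma$, and $r_\rho$ is formed from linear combinations of these pullbacks. Hence $r_\rho$ is equivariant.
\end{proof}

\section{Application to locality}\label{secLocality}

\subsection{The local maps}\label{ssLocalMaps}
Keep $\tau$ and $I=\Sigma\setminus\tau$, and let $\pr:\Fl_\Sigma\to\Fl_I$ be the projection. Put $\mathcal J=j_!\Loc(\JL_\Sigma)$ on $\Fl_\Sigma$.

By \eqref{eqCompose} and base change, the restriction of $\pr_*\mathcal J$ to $\Fl_I^{\bc}$ is $\Loc(\Psi_\tau)$. So there is a canonical map $j_!\Loc(\Psi_\tau)\to\pr_*\mathcal J$. Together with the inclusion $V_\tau\to\mL_\tau^+$, it gives
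\begin{equation}\label{eqPartial}
\Phi_I^+(\Psi_\tau)\to R\Gamma\bigl(\Fl_\Sigma,\mathcal J\otimes(\mL_I^+\boxtimes V_\tau)\bigr)\to R\Gamma(\Fl_\Sigma,\mathcal J\otimes\mL^+_\Sigma)=\Phi^+_\Sigma(\JL_\Sigma).
\end{equation}
Since $\Psi_\tau=D_\tau\otimes\JL_I[-1]$, the induced map in degree $d$ has the form
\[
\partial_\tau:D_\tau\otimes\HH_I^+\to\HH_\Sigma^+ .
\]
This is the map of the introduction. Its construction is purely local.

We will have to compare a uniformization in one step with a uniformization in two steps. The next lemma makes this harmless.

\begin{lem}\label{lemRigid}
Let $W=\mm\otimes\JL_\Sigma$, with trivial actions of $G$ and $G_I$. Every $G\times G_I\times G_\Sigma$-equivariant automorphism of the constant sheaf $W$ on $\mM_I\times\mM^\tau$ is given by an element of $\GL(\mm)$.
\end{lem}
\begin{proof}
A horizontal section of a constant sheaf on a connected smooth rigid space is constant. By $G$-equivariance the automorphism descends to $(\mM_I/G)\times\mM^\tau$. The first factor is connected, so the automorphism is pulled back from $\mM^\tau$. By $G_I$-equivariance it descends to the connected space $\mM^\tau/G_I$, so it is constant. It commutes with $G_\Sigma$, and Schur's lemma concludes.
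\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{propImage}
Identify $H^d(A_\Sigma^+)$ with $\mm\otimes\HH_\Sigma^+$ by Corollary \ref{corPieces}. Then the image of $\delta_\tau$ is $\mm\otimes\partial_\tau(\ell_\tau\otimes\HH_I^+)$.
\end{prop}
\begin{proof}
Let $\mathcal I=\mF_\emptyset^\Sigma(\Sigma,k)$. The identification in the statement comes from the isomorphism $\mathcal I\cong\mm\otimes\mathcal J$ of Proposition \ref{propClean}.

In the triangle $\Fib(f)\to\Fib(gf)\to\Fib(g)$, the connecting map is the composite of $\Fib(g)\to\mathrm{source}(g)$ with $\mathrm{target}(f)\to\Fib(f)[1]$. Since $d_\tau$ and $\bar d_\tau$ commute, $\delta_\tau$ is therefore induced by the composite
\[
\dR_{I,\tau}(\nabla^{s_\tau k,k})[-1]\to\dR_{\Sigma,\tau}(\nabla^{k,k})\to\dR_{\Sigma,\emptyset}(\nabla^{k,k}).
\]
By Theorem \ref{thmGeom}(1), the second arrow is induced by $V_\tau\to\mL_\tau^+$. So on $\chi$-parts it is the second arrow of \eqref{eqPartial}, tensored with $\mm$.

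The first arrow is obtained by applying $R\Gamma(\Fl_I,-\otimes\mL_I^+)\otimes V_\tau$ to the map
\[
\alpha:\mF_\emptyset^I(I,s_\tau k)[-1]\to\mF_\emptyset^I(\Sigma,k)=\pr_*\mathcal I
\]
given by the stupid filtration in the direction $\tau$. By Proposition \ref{propClean}, both sheaves are extended by zero from $\Fl_I^{\bc}$. By Theorem \ref{thmGeom}(2), $\alpha$ is $j_!\Loc$ of the inclusion of the Hodge filtration
\[
H^0(X,\omega_I^{s_\tau k})_\chi[-1]\to R\Gamma_{\dR}(X,\mV)_\chi .
\]
Under \eqref{eqPsi}, this is the inclusion $\mm\otimes\ell_\tau\otimes\JL_I[-1]\to\mm\otimes\Psi_\tau$.

We now have two identifications of $\pr_*\mathcal I|_{\Fl_I^{\bc}}$ with $\mm\otimes\Loc(\Psi_\tau)$. One comes from $\mathcal I\cong\mm\otimes\mathcal J$. The other comes from Theorem \ref{thmGeom}(2) with $I_0=I$, followed by \eqref{eqUnif}. Each is the direct image of an equivariant trivialization of the pullback of $\mathcal I$ to $\mM_I\times\mM^\tau$. By Lemma \ref{lemRigid} they differ by an element of $\GL(\mm)$, and this preserves the subobject $\mm\otimes\Loc(\ell_\tau\otimes\JL_I)[-1]$.

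So, up to an automorphism of $\mm$, the map $\delta_\tau$ is the restriction of $\mm\otimes\eqref{eqPartial}$ to $\mm\otimes\Phi^+_I(\ell_\tau\otimes\JL_I[-1])$. Taking cohomology in degree $d$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Part (a) was proved in Proposition \ref{propK}. Part (b) follows from the exact sequence \eqref{eqPres} and Proposition \ref{propImage}. For (c), give $D_\tau$ the action of Proposition \ref{propHK}. Then $\iota_\rho$ is equivariant and carries $\ell_\tau$ to the Hodge line by definition. It is unique up to a scalar by hypothesis (4) and Schur's lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLocal}]
The representations $\rho$ and $\rho'$ have the same weights and the same $\pi_p$. So they give the same spaces $\HH_I^+$, the same maps $\partial_\tau$ and the same Weil representations $D_\tau$.

An isomorphism $\rho_p\cong\rho'_p$ induces an isomorphism $D_\tau(\rho)\cong D_\tau(\rho')$ that respects both the Weil group action and the Hodge line. By Schur's lemma it is a scalar multiple of $\iota_{\rho'}\iota_\rho^{-1}$. Hence $\rho$ and $\rho'$ define the same line $\ell_\tau$ for every $\tau$. Theorem \ref{thmMain}(b) gives the result.
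\end{proof}

\end{document}
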